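\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\pH}{{}^p\!H}

\begin{document}

\title{A B\'ezout inequality for exponential sums on ${\bf A}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every constructible $\ell$-adic complex $K$ on $\A^n$ in characteristic $p$ we attach an integer $\mu(K)$ that bounds the sum of its Betti numbers, is invariant under Fourier transform, and satisfies $\mu(K\otimes K')\leq\mu(K)\mu(K')$. There is no hypothesis on ramification and no constant depending on $n$. As a consequence, the factorial constant in the tensor product inequality of Sawin's quantitative sheaf theory can be replaced by a cubic polynomial. We also prove that the $L$-function of any polynomial of degree $\delta\geq2$ in $n$ variables has total degree at most $(\delta-1)^n$, which is best possible.
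\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$, a power $q$ of $p$, and a nontrivial character $\psi$ of ${\bf F}_p$. A polynomial $f\in{\bf F}_q[x_1,\ldots,x_n]$ of degree $\delta\geq2$ gives rise to the sums
\begin{equation}
S_i(f)=\sum_{x\in({\bf F}_{q^i})^n}\psi({\rm Trace}_{{\bf F}_{q^i}/{\bf F}_p}f(x))
\end{equation}
and to the rational function
\begin{equation}
L(f;t)=\exp\biggl(\sum_{i\geq1}S_i(f)\frac{t^i}{i}\biggr).
\end{equation}
The number of its zeros and poles, counted with multiplicity, is its {\it total degree}. Choose a prime $\ell\neq p$, put $E=\bar{\bf Q}_\ell$, and identify $E$ with ${\bf C}$. The reciprocal zeros and poles are eigenvalues of Frobenius on the groups $H^i_c(\A^n,\cL_f)$, $n\leq i\leq 2n$, where $\cL_f$ is the Artin--Schreier sheaf and cohomology is taken over $\bar{\bf F}_q$. In the nonsingular case these groups were determined by Deligne \cite[8.4, 8.5]{DE1}.

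\begin{theorem}\label{deligne}
If $p\nmid\delta$ and the leading form of $f$ is nonsingular, then $H^i_c(\A^n,\cL_f)$ vanishes for $i\neq n$, while for $i=n$ it has dimension $(\delta-1)^n$ and is pure of weight~$n$.
\end{theorem}

Adolphson and Sperber \cite{AS2} treat singular leading forms. They filter the Koszul complex of $df$ by degree and assume that the $e$-th term of the spectral sequence is concentrated in total degree $n$, where $(1+p/(p-1)^2)(e-1)<\delta$. They show that $L(f;t)^{(-1)^{n+1}}$ is then a polynomial of degree $M_f$, the number of solutions of $df=0$ counted with multiplicity. The total degree is thus an intersection number, and B\'ezout's theorem bounds it by $(\delta-1)^n$.

For arbitrary $f$ this description fails. The critical locus may have positive dimension, there may be contributions from infinity, and $df$ does not see $p$-th powers. We shall show that B\'ezout's inequality nevertheless survives at the level of cohomology, for all polynomials and indeed for all $\ell$-adic coefficients.

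Let $k$ be an algebraically closed field of characteristic $p$. For a variety $X$ over $k$ write $D(X)=D^b_c(X,E)$, and for $K\in D(X)$ put
\[ h^i_c(X,K)=\dim H^i_c(X,K),\qquad B_c(X,K)=\sum_ih^i_c(X,K). \]
Two kinds of unconditional bounds have been available. The first concerns explicit sheaves. Bombieri \cite{BO} bounded the total degree of $L(f;t)$ by $(4\delta+5)^n$, and Adolphson and Sperber \cite{AS1} gave bounds in terms of Newton polyhedra. Katz \cite{KA2} proved $B_c(\A^n,\cL_f)\leq3(\delta+2)^n$. Wan and Zhang \cite{WZ}, estimating the Betti numbers one at a time, obtained $(\delta+1)^n$.

The second kind concerns arbitrary complexes. Sawin \cite{SFFK} defines the {\it complexity\/} $c(K)$ of $K\in D(\PP^n)$ as the maximum of $B_c(\PP^m,K)$ over generic linear subspaces $\PP^m$, $0\leq m\leq n$. His theory rests on an inequality
\begin{equation}\label{sawin}
c(K\otimes K')\leq C_n\,c(K)c(K'),
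\end{equation}
and the explicit constant in \cite[section 8]{SFFK} grows factorially with $n$. So do the bounds of Hu and Teyssier \cite{HT} in terms of rank and conductor. Such growth is harmless when $n$ is fixed. When $q$ is fixed and $n$ grows, as in analytic number theory over ${\bf F}_q[T]$, it outweighs any possible saving, since the sum has only $q^n$ terms. Bounds exponential in $n$ have therefore been proved separately for each class of sheaves, as in \cite{SS}.

Let $\cN$ be a lisse sheaf of rank one on $\A^1$ with Swan conductor $2$ at infinity. For $K\in D(\A^n)$ we define the {\it multiplicity\/}
\begin{equation}\label{defmu}
\mu(K)=B_c(\A^n,K\otimes\cL_{l_0}\otimes l_1^*\cN\otimes\cdots\otimes l_n^*\cN),
\end{equation}
where $l_0,\ldots,l_n$ are general polynomials of degree one. It does not depend on $\cN$ (Lemma \ref{slopes}). For odd $p$ one may take $\cN=\cL_{x^2}$, and then $\mu(K)=B_c(\A^n,K\otimes\cL_Q)$ for a general quadratic polynomial $Q$. We write $\pH^iK$, $DK$, and $\hat K$ for the perverse cohomology sheaves, the Verdier dual, and the Fourier transform of $K$. Our main result is the following.

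\begin{theorem}\label{main}
The multiplicity has these properties.
\begin{enumerate}
\item[(a)] It is positive on nonzero complexes, subadditive in distinguished triangles, and additive in short exact sequences of perverse sheaves. Moreover $\mu(K)=\sum_i\mu(\pH^iK)$.
\item[(b)] $\mu(DK)=\mu(\hat K)=\mu(K)$.
\item[(c)] $\mu(K\boxtimes K')=\mu(K)\mu(K')$ for $K\in D(\A^n)$ and $K'\in D(\A^m)$.
\item[(d)] If $u:\A^n\to\A^m$ is affine-linear, none of the functors $u^*,u^!,u_*,u_!$ increases $\mu$. In particular, $B_c(\A^n,K)\leq\mu(K)$.
\item[(e)] $\mu(K\otimes K')\leq\mu(K)\mu(K')$ for $K,K'\in D(\A^n)$.
\item[(f)] $\mu(\cL_f)\leq(\delta-1)^n$ if $f\in k[x_1,\ldots,x_n]$ has degree at most $\delta$, $\delta\geq2$.
\end{enumerate}
\end{theorem}

{\it Remark}. Properties (a)--(c) are those of Bernstein's multiplicity of a holonomic module over the Weyl algebra \cite{BN}, which suggested the definition. Property (e) is modelled on the B\'ezout inequality for improper intersections \cite{HE}. The invariant also extends $M_f$. Suppose $p$ is odd and $f$ satisfies the hypothesis of \cite{AS2} with $e\leq\delta-2$. Adding $Q$ to $f$ does not alter the $e$-th term of the spectral sequence, so \cite[Corollary 1.16]{AS2} gives $\mu(\cL_f)=M_f$.

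On $\A^1$ the multiplicity is given by formula \eqref{sigma} with $s=2$. For example, it is $2$ for a Kummer sheaf and $2m$ for a Kloosterman sheaf of rank $m$, both extended by zero. By (d) and (e), any sheaves ${\mathcal F}_i$ on $\A^1$ and any affine-linear functions $u_i$ satisfy
\[ B_c\Bigl(\A^n,\bigotimes_iu_i^*{\mathcal F}_i\Bigr)\leq\prod_i\mu({\mathcal F}_i), \]
whatever the number of variables. Nonlinear maps are controlled as well.

\begin{corollary}\label{maps}
Let $F:\A^n\to\A^m$ be given by polynomials of degree at most $\delta$, $\delta\geq1$. Each of $F^*,F^!,F_*,F_!$ multiplies $\mu$ by at most $\delta^{n+m}$. If $F$ can be computed with $t$ multiplications and any number of affine-linear operations, the factor $\delta^{n+m}$ may be replaced by $8^t$.
\end{corollary}

Comparing $\mu$ with the complexity gives the following form of \eqref{sawin}.

\begin{theorem}\label{complexity}
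For all $K,K'\in D(\PP^n)$,
\[ c(K\otimes K')\leq16(n+1)^3c(K)c(K'). \]
\end{theorem}

For the sheaves $\cL_f$ we prove more than (d) and (f) provide.

\begin{theorem}\label{sharp}
Let $f\in k[x_1,\ldots,x_n]$ have degree at most $\delta$, $\delta\geq2$. Then
\[ \sum_{j=0}^n(\delta-1)^j\,h^{n+j}_c(\A^n,\cL_f)\leq(\delta-1)^n. \]
In particular, if $f$ is defined over ${\bf F}_q$, the total degree of $L(f;t)$ is at most $(\delta-1)^n$.
\end{theorem}

{\it Remark}. The case $p\mid\delta$ is allowed. Equality holds whenever $f$ involves only some of the variables and satisfies the hypothesis of Theorem \ref{deligne} in those variables. Over ${\bf C}$, the analogous inequality for the Milnor fibre of a homogeneous polynomial follows from Massey's results on L\^e numbers \cite{MA}.

It follows that any asymptotic saving, however it is obtained, holds with Deligne's constant and with no dependence on $n$.

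\begin{corollary}\label{saving}
Let $0\leq\kappa\leq n$, and suppose that $S_i(f)=O(q^{i(n-\kappa/2)})$ as $i\to\infty$. Then for every $i\geq1$,
\[ |S_i(f)|\leq(\delta-1)^\kappa q^{i(n-\kappa/2)}. \]
\end{corollary}

We do not consider here the purity conjecture of \cite{AS2}. We do obtain an effective form of the generic purity theorem of Katz and Laumon \cite{KL}.

\begin{corollary}\label{generic}
For every $f\in{\bf F}_q[x_1,\ldots,x_n]$ of degree $\delta\geq2$ there is a nonzero polynomial $\Delta$ over $\bar{\bf F}_q$, of degree at most $(\delta-1)^n$, with the following property. If $\xi\in(\bar{\bf F}_q)^n$ and $\Delta(\xi)\neq0$, then $H^i_c(\A^n,\cL_{f+\xi\cdot x})$ vanishes for $i\neq n$ and is pure of weight $n$ for $i=n$.
\end{corollary}

The heart of Theorem \ref{main} is (c), from which (e) follows by restriction to the diagonal. A general quadratic polynomial on $\A^n\times\A^m$ has cross terms, and semicontinuity shows only that deleting them cannot increase the Euler characteristic. To see that nothing is lost, we homogenize $K$ with an extra variable, so that its behavior at infinity is recorded by a singular support. The theorems of Beilinson \cite{BE2} and Saito \cite{SA2} then give local acyclicity at infinity as the cross terms tend to zero. The extra variable is suggested by a construction of Tamarkin \cite{TA} in symplectic topology.

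This argument occupies section 4. It cannot be applied directly to quadratic twists when $p=2$. We therefore introduce in section 3 multiplicities $\mu_s$ for a dense set of slopes $s>1$ and show that they vary continuously with $s$. They also yield Theorem \ref{sharp}, which does not depend on section 4.

\section{$\ell$-adic cohomology}

We collect here the facts to be used. All functors are derived, Tate twists are omitted, and $\chi$ denotes the Euler characteristic with compact support. ``General'' means lying in a suitable dense open subset of the parameter space. Betti numbers in a family are constructible functions, so they have a general value, which may be found by choosing the parameters one after another.

By Artin's theorem, $u_!$ is left exact for the perverse $t$-structure when $u$ is affine \cite[4.1.2]{BBD}. A perverse sheaf on $\A^n$ restricts, after a shift by $m-n$, to a perverse sheaf on a general translate of any $m$-dimensional linear subspace. We have $\chi(X,DK)=\chi(X,K)$ by \cite{LA1}. The Fourier transform
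\[ \hat K={\rm pr}_{2!}({\rm pr}_1^*K\otimes\cL_{x\cdot y})[n] \]
is an equivalence that preserves perversity and commutes with $\boxtimes$. For linear $u$ it exchanges $u_!$ and $({}^tu)^*$ up to a shift, and
\begin{equation}\label{plancherel}
R\Gamma_c(\A^n,\hat K\otimes K')\simeq R\Gamma_c(\A^n,K\otimes\hat K')
\end{equation}
(see \cite[1.2, 1.3]{LA2}).

Let $P$ be perverse on $\A^1$. Let $m$ be the generic rank of ${\mathcal H}^{-1}P$ and $\lambda_1,\ldots,\lambda_m$ its slopes at infinity \cite[Chapter 1]{KA1}. Put
\[ {\rm loc}(P)=\sum_{x\in k}\bigl(m+{\rm Swan}_x({\mathcal H}^{-1}P)+\chi(P_x)\bigr), \]
a sum of nonnegative terms. The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{gos}
\chi(\A^1,P)={\rm loc}(P)+\sum_{i=1}^m(\lambda_i-1).
\end{equation}
For $s>1$ define
\begin{equation}\label{sigma}
\sigma_s(P)={\rm loc}(P)+\sum_{i=1}^m(\max(\lambda_i,s)-1).
\end{equation}
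Comparing term by term, we see that
\begin{equation}\label{mono}
\sigma_s(P)\leq\sigma_{s'}(P)\leq\frac{s'-1}{s-1}\,\sigma_s(P)\qquad\text{for $s\leq s'$}.
\end{equation}
We extend ${\rm loc}$ and $\sigma_s$ additively to the Grothendieck group of $D(\A^1)$.

Say that a nonzero constructible sheaf on $\A^1$ has {\it type\/} $s$, where $s>1$, if its stalks all have the same dimension, it is tame at every point of $\A^1$, and its slopes at infinity all equal $s$. Let $\Sigma$ be the set of $s$ for which there is a {\it lisse\/} sheaf of type $s$.

\begin{lemma}\label{exist}
The set $\Sigma$ contains every fraction $b/a>1$ with $p\nmid b$. There is a lisse sheaf $\cN$ of rank one and type $2$, and the Fourier transform of $\cN[1]$ is $\cN'[1]$ for another such sheaf $\cN'$.
\end{lemma}

{\it Proof}. Take the Kloosterman sheaf on $\Gm$ attached to $a$ distinct characters of order dividing $b$. Its slopes at infinity are $1/a$, and its monodromy at $0$ is the direct sum of these characters \cite[4.1.1, 7.4.1]{KA1}. Its pullback by $x\mapsto x^b$ therefore extends to a lisse sheaf of type $b/a$.

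For odd $p$ take $\cN=\cL_{x^2}$. For $p=2$ take the Artin--Schreier--Witt sheaf of order $4$ attached to the Witt vector $(x,0)$, whose Swan conductor is $2$. The last assertion is a case of Laumon's result that the Fourier transform takes a lisse sheaf of rank $r$ and type $s$ to one of rank $r(s-1)$ and type $s/(s-1)$ \cite[2.3, 2.4.3]{LA2}.

\begin{lemma}\label{onevar}
Let $P\in D(\A^1)$ and let $\cM$ have rank $r$ and type $s$. For all but finitely many $u\in k^\times$,
\[ \chi(\A^1,P\otimes[x\mapsto ux]^*\cM)=r\,\sigma_s(P). \]
\end{lemma}

{\it Proof}. We may assume $P$ perverse. The twist multiplies ${\rm loc}(P)$ by $r$, and it replaces a slope $\lambda_i\neq s$ by $r$ slopes equal to $\max(\lambda_i,s)$. By \eqref{gos} it remains to see that the same is true for almost all $u$ when $\lambda_i=s$.

Let $I$ be the inertia group at infinity. On a representation of slope $s$, the abelian group $I^s/I^{s+}$ acts through finitely many nontrivial characters. The refined Swan conductor \cite[1.24, 1.25]{SA1} embeds its character group canonically in the line ${\rm Hom}_k({\mathfrak m}^s/{\mathfrak m}^{s+},k\,dx/x)$, where ${\mathfrak m}^s$ is the valuation filtration of the separable closure of $k((1/x))$. If $s=b/a$, an automorphism extending $x\mapsto ux$ acts on this line by a scalar whose $a$-th power is $u^{\pm b}$. It therefore carries a character occurring in $\cM$ to the inverse of one occurring in $P$ for only finitely many $u$. For all other $u$ the slopes in question remain equal to $s$.

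\section{The multiplicities $\mu_s$}

Let $\cM_i$ have rank $r_i$ and type $s_i$ for $1\leq i\leq n$. For a tuple $l=(l_0,\ldots,l_n)$ of polynomials of degree at most one on $\A^n$, put
\[ T(l)=\cL_{l_0}\otimes l_1^*\cM_1\otimes\cdots\otimes l_n^*\cM_n. \]

\begin{lemma}\label{slopes}
For $K\in D(\A^n)$, the general value of $\chi(\A^n,K\otimes T(l))/(r_1\cdots r_n)$ depends only on $K$ and the $s_i$. Denote it by $\chi_s(K)$ when all $s_i$ equal $s$. If $K$ is perverse and $s\leq s'$ belong to $\Sigma$, then
\begin{equation}\label{cont}
\chi_s(K)\leq\chi_{s'}(K)\leq\Bigl(\frac{s'-1}{s-1}\Bigr)^n\chi_s(K).
\end{equation}
\end{lemma}

{\it Proof}. We change the sheaves one at a time, say $\cM_1$ to $\cM_1'$. Choose $l_1,\ldots,l_n$ and then $l_0$ so that $l$ is general for both tuples of sheaves. Put
\[ K'=K\otimes l_2^*\cM_2\otimes\cdots\otimes l_n^*\cM_n,\qquad P=l_{1!}(K'\otimes\cL_{l_0}). \]
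The tuple $(l_0,ul_1,l_2,\ldots,l_n)$ is still general for almost all $u$. By the projection formula and Lemma \ref{onevar}, the two values to be compared are $\sigma_{s_1}(P)/(r_2\cdots r_n)$ and $\sigma_{s_1'}(P)/(r_2\cdots r_n)$. This proves the first assertion.

If $K$ is perverse and the $\cM_i$ are lisse, then $K'$ is perverse. Up to a lisse twist of rank one, $\hat P$ is the restriction of $\hat K'[1-n]$ to the line $dl_0+k\,dl_1$. Since $l_0$ is general, $\hat P$ is perverse, and so is $P$. Applying \eqref{mono} $n$ times gives \eqref{cont}.

\medskip
From now on let $s\in\Sigma$, and take every $\cM_i$ to be one lisse sheaf $\cM$ of rank $r$ and type $s$. Define
\[ \mu_s(K)=r^{-n}B_c(\A^n,K\otimes T(l))\qquad\text{for general $l$}. \]
Thus $\mu=\mu_2$. Suppose $K$ is perverse. Then $R\Gamma_c(\A^n,K\otimes T(l))[n]$ is the stalk at $dl_0$ of the Fourier transform of the perverse sheaf $K\otimes\bigotimes_il_i^*\cM$. For general $l$, therefore, only $H^0_c(\A^n,K\otimes T(l))$ can be nonzero. For arbitrary $K$ and general $l$ we deduce
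\begin{equation}\label{exact}
H^i_c(\A^n,K\otimes T(l))\simeq H^0_c(\A^n,\pH^iK\otimes T(l)),\qquad
\mu_s(K)=\sum_i\chi_s(\pH^iK).
\end{equation}
In particular $\mu_s$ is independent of $\cM$ and is additive on perverse sheaves. By its definition it is subadditive in triangles.

\begin{lemma}\label{fourier}
We have $\mu(DK)=\mu(\hat K)=\mu(K)$.
\end{lemma}

{\it Proof}. We may assume $K$ perverse. The dual of $K\otimes T(l)$ is $DK\otimes T(l)^\vee$, and $\cN^\vee$ has type $2$, so $\chi_2(DK)=\chi_2(K)$. Write a general $l$ in the form
\begin{equation}\label{param}
(l_1,\ldots,l_n)=g(x-c),\qquad dl_0=\xi,\qquad g\in GL_n.
\end{equation}
The Fourier transform of $T(l)[n]$ is a complex of the same kind, with $\cN$ replaced by $\cN'$ and $(g,c,\xi)$ by $({}^tg^{-1},-\xi,c)$. Now apply \eqref{plancherel}.

\medskip
The next lemma is an instance of the specialization principle used in \cite{WZ}.

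\begin{lemma}\label{special}
If $K$ is perverse, then $h^0_c(\A^n,K\otimes T(l))\leq r^n\mu_s(K)$ for every $l$.
\end{lemma}

{\it Proof}. Join $l$ to a general tuple by a line. The sheaves $T$ along this line form a lisse sheaf ${\mathcal T}$ on $\A^n\times\A^1$. By Artin's theorem, $R={\rm pr}_{2!}({\rm pr}_1^*K\otimes{\mathcal T})[1]$ lies in perverse degrees $\geq0$. Hence ${\mathcal H}^{-1}R$ has no nonzero section with finite support, and each of its stalks injects into the generic stalk.

\begin{proposition}\label{projection}
Let $\pi:\A^n\to\A^{n-1}$ forget the last coordinate, and put
\[ \nu_s(K)=\sum_j(s-1)^j\mu_s(\pH^jK). \]
Then $\nu_s(\pi_!K)\leq\nu_s(K)$ for all $K\in D(\A^n)$.
\end{proposition}

{\it Proof}. The functor $\pi_!$ has perverse amplitude $[0,1]$. Thus $\pH^j\pi_!K$ is an extension of $\pH^0\pi_!\pH^jK$ by $\pH^1\pi_!\pH^{j-1}K$, and it suffices to treat perverse $K$. Put $P_j=\pH^j\pi_!K$. By \cite[4.2.6]{BBD} the adjunction map gives an exact sequence of perverse sheaves
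\[ 0\to K'\to K\to\pi^*P_1[1]\to0. \]
Since $\pi_!\pi^*P_1[1]=P_1[-1]$, we have $\pH^0\pi_!K'=P_0$.

Choose $l_0,\ldots,l_{n-1}$ general on $\A^{n-1}$. With $l_n=0$, the projection formula and \eqref{exact} give
\[ h^0_c(\A^n,K'\otimes T(l))=r^n\mu_s(P_0). \]
With $l_n=x_n$, the K\"unneth formula and $h^1_c(\A^1,\cM)=r(s-1)$ give
\[ h^0_c(\A^n,\pi^*P_1[1]\otimes T(l))=r^n(s-1)\mu_s(P_1). \]
Applying Lemma \ref{special} to both, we obtain
\[ \mu_s(P_0)+(s-1)\mu_s(P_1)\leq\mu_s(K')+\mu_s(\pi^*P_1[1])=\mu_s(K). \]

\begin{lemma}\label{poly}
If $\deg f\leq\delta$, $\delta\geq2$, and $s=b/a>\delta$ with $p\nmid ab$, then $\mu_s(\cL_f)=(s-1)^n$.
\end{lemma}

{\it Proof}. By Lemma \ref{slopes} we may compute $\chi_s(\cL_f)$ with any sheaf of type $s$, lisse or not. Take the direct sum of $[z\mapsto z^a]_*\cL_{z^b}$ and a skyscraper sheaf of dimension $a-1$ at $0$. Write $f+l_0=f'(l_1,\ldots,l_n)$. Expanding the tensor product gives
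\[ a^n\chi_s(\cL_f)=\sum_{J\subseteq\{1,\ldots,n\}}(a-1)^{n-|J|}\chi(\A^J,\cL_{f_J}), \]
where $f_J$ is the restriction of $\sum_iz_i^b+f'(z_1^a,\ldots,z_n^a)$ to the coordinate subspace $\A^J$. Since $a\delta<b$, Theorem \ref{deligne} (which extends to any $k$ by specialization) gives $\chi(\A^J,\cL_{f_J})=(1-b)^{|J|}$. The sum is thus $(a-b)^n$. As $\cL_f[n]$ is perverse, the lemma follows.

\medskip
{\it Proof of Theorem \ref{sharp}}. Take $s$ as in Lemma \ref{poly} and apply Proposition \ref{projection} $n$ times, starting from $\cL_f[n]$. This gives
\[ \sum_j(s-1)^jh^{n+j}_c(\A^n,\cL_f)\leq(s-1)^n. \]
Now let $s$ decrease to $\delta$.

\section{External products}

In this section we prove Theorem \ref{main}(c). Let $\Lambda$ be a finite field of characteristic $\ell$ containing the $p$-th roots of unity, and let $F$ be a constructible complex of $\Lambda$-modules on a smooth variety $X$. Beilinson \cite[1.3, 1.4]{BE2} constructs a closed conical subset $SS(F)\subseteq T^*X$ of dimension at most $\dim X$, whose formation commutes with smooth pullback. A morphism from $X$ to a smooth variety is universally locally acyclic relative to $F$ if it pulls back no nonzero covector into $SS(F)$. Saito \cite[Theorem 2.2]{SA2} proves
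\begin{equation}\label{ss}
SS(F\boxtimes F')\subseteq SS(F)\times SS(F').
\end{equation}
If $\Gm$ acts on $X$, we call $F$ {\it homogeneous\/} when its pullbacks to $\Gm\times X$ by the action and by the projection are isomorphic. Comparing the singular supports of these pullbacks shows that $SS(F)$ is then stable under $\Gm$ and annihilates the vector field of the action.

\begin{proposition}\label{constant}
Let $\Gm$ act on $X=\A^N$ with positive weights $d_1,\ldots,d_N$, and let $F$ be a homogeneous complex of $\Lambda$-modules on $X$. Let $\{h_g\}_{g\in U}$ be an algebraic family of polynomials on $X$, weighted homogeneous of a degree $b$ prime to $p$, where $U$ is open in an affine space. Suppose that $dh_g(v)\notin SS(F)$ for all $g\in U$ and all $v\neq0$. Then $\chi(X,F\otimes\cL_{h_g})$ is independent of $g$.
\end{proposition}

{\it Proof}. Let $Y\subseteq X$ be locally closed and $\Gm$-stable, and let $\phi:Y\to\Gm$ be homogeneous of degree $d>0$. The pullback of $\phi_!F$ by the $d$-th power map is constant. That map is composed of a Kummer covering and a universal homeomorphism, so the cohomology sheaves of $\phi_!F$ are lisse and tame. Hence
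\[ \chi(Y,F)=0,\qquad\chi(Y,F\otimes\cL_\phi)=-\chi(\phi^{-1}(1),F). \]
Apply the second formula to $\phi=h_g$ on $\{h_g\neq0\}$. Apply the first to $\phi=v_i$ on the part of $\{h_g=0\}$ where $v_i$ is the first nonzero coordinate. We get
\[ \chi(X,F\otimes\cL_{h_g})=\chi(F_0)-\chi(h_g^{-1}(1),F). \]

It remains to show that the last term is constant. For this we may assume that $U$ is open in a line. Call a complex on a scheme over $U$ {\it acyclic\/} if it has no vanishing cycles at any point of $U$. Embed $X$ as the open set $v_0\neq0$ in
\[ \PP={\rm Proj}\;k[v_0,v_1,\ldots,v_N],\qquad\deg v_0=1,\quad\deg v_i=d_i. \]
Let $\cG$ be the extension by zero to $U\times\PP$ of the pullback of $F$ to $\{h_g(v)=1\}\subseteq U\times X$. Since $\PP$ is proper, it is enough to prove that $\cG$ is acyclic. It vanishes near $U\times\{0\}$, so we need only consider the charts $\PP_i=\{v_i\neq0\}$ with $i\geq1$.

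Put $X^\circ=X\setminus\{0\}$. By hypothesis, the map
\[ U\times X^\circ\to U\times\A^1,\qquad(g,v)\mapsto(g,h_g(v)), \]
pulls back no nonzero covector into $T^*_UU\times SS(F)$. It is therefore universally locally acyclic relative to $F$. Base change by $v_0\mapsto v_0^b$ shows that $F$ is acyclic on $\{h_g(v)=v_0^b\}\subseteq U\times X^\circ\times\A^1$, and also on its closed subset $v_0=0$. Hence the extension by zero $\cG'$ of $F$ from $\{h_g(v)=v_0^b\neq0\}$ to $U\times X^\circ\times\A^1$ is acyclic. It is also homogeneous.

Let $X_i\subseteq X$ be the hyperplane $v_i=1$. The action map $\Gm\times X_i\times\A^1\to X^\circ\times\A^1$ is the base change by $v_i$ of the $d_i$-th power map $\Gm\to\A^1$. It is composed of a universal homeomorphism and an \'etale map, so the pullback of $\cG'$ is acyclic. By homogeneity, this pullback comes by the smooth projection from the restriction of $\cG'$ to $U\times X_i\times\A^1$. That restriction is thus acyclic. Again by homogeneity, it is $\rho^*\cG$, where
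\[ \rho:X_i\times\A^1\to\PP_i,\qquad(v,v_0)\mapsto[v_0:v]. \]
The map $\rho$ is finite, so $\rho_*\rho^*\cG=\cG\otimes\rho_*\Lambda$ is acyclic.

Over $X\cap\PP_i$ the map $\rho$ is, up to a universal homeomorphism, an \'etale covering with cyclic group $\Gamma$. The exact sequence
\[ 0\to\Lambda\to\Lambda[\Gamma]\to\Lambda[\Gamma]\to\Lambda\to0 \]
gives an exact sequence of lisse sheaves there, which we tensor with $\cG$. The two middle terms are acyclic on $U\times\PP_i$. Hence the vanishing cycles satisfy $R\Phi\cG\simeq R\Phi\cG[2]$ on $\PP_i$. Being bounded, they are zero. This proves the proposition.

\medskip
To use it we must express the sheaves $\cM$ through weighted homogeneous polynomials.

\begin{lemma}\label{phase}
For odd $p$ let $(a,b)=(1,2)$. For $p=2$ let $a\geq3$ be odd and $b=2a-1$. There exist an affine space $W$ with positive weights and a polynomial $\varphi(y,w)$ on $\A^1\times W$, weighted homogeneous of degree $b$ when $y$ has weight $a$, such that:
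\begin{enumerate}
\item[(i)] up to an even shift, ${\rm pr}_{1!}\cL_\varphi$ is a lisse sheaf $\cM$ of type $b/a$;
\item[(ii)] the set $Z\subseteq\A^1\times W$ on which the partial derivatives of $\varphi$ along $W$ vanish is a curve, and neither $y$ nor $\eta=\partial\varphi/\partial y$ vanishes on $Z\setminus\{0\}$.
\end{enumerate}
\end{lemma}

{\it Proof}. For odd $p$ take $W=0$ and $\varphi=y^2$. For $p=2$ give $w_1,w_2$ the weights $a-1,1$ and take
\[ \varphi=yw_1+w_1^2w_2+w_1w_2^a+w_2^b. \]
The equations of $Z$ are $y=w_2^a$ and $w_1^2+w_1w_2^{a-1}+w_2^{2a-2}=0$. Thus $\eta=w_1=\omega w_2^{a-1}$ on $Z$, with $\omega$ a primitive cube root of unity. This proves (ii).

Substitute $w_2=u^2$ and use $\cL_{h^2}\simeq\cL_h$. This replaces $\varphi$ by $w_1(y+u+u^{2a})+u^b$. Integrating over $w_1$ gives $\cM=\gamma_*\cL_{u^b}$, where $\gamma(u)=u+u^{2a}$ is finite \'etale of degree $2a$. So $\cM$ is lisse. Since $\chi(\A^1,\cM)=1-b$ and $\chi(\A^1,\gamma_*E)=1$, the Swan conductors of $\cM$ and $\gamma_*E$ at infinity are $2b$ and $b$.

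At infinity $\gamma$ is a tame extension of degree $a$ followed by a quadratic extension, with character $\theta$, say. The local representations of $\gamma_*E$ and $\cM$ are induced from $1\oplus\theta$ and from a representation $R$ of dimension two, itself induced from the quadratic extension. Tame induction preserves Swan conductors, so ${\rm Swan}(\theta)=b$ and ${\rm Swan}(R)=2b$. If $R$ had two distinct slopes, it would be reducible, hence of the form $\alpha\oplus\alpha\theta$, and ${\rm Swan}(\theta)$ would be the larger slope, which exceeds $b$. Thus both slopes of $R$ are $b$, and all slopes of $\cM$ are $b/a$.

\medskip
Let $GL_n$ act on $T^*\A^n$ by $g(x,\xi)=(gx,{}^tg^{-1}\xi)$. A point $z\in Z^n$ determines a point $(y(z),\eta(z))\in T^*\A^n$.

\begin{lemma}\label{moving}
Let $C\subseteq T^*\A^n$ be closed, of dimension at most $n$, and stable under $(x,\xi)\mapsto(\lambda^ax,\lambda^{b-a}\xi)$ for $\lambda\in\Gm$. For general $g\in GL_n$, no nonzero $z\in Z^n$ satisfies $(y(z),\eta(z))\in gC$.
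\end{lemma}

{\it Proof}. Consider the triples $(g,(x,\xi),z)\in GL_n\times C\times(Z^n\setminus\{0\})$ with $g(x,\xi)=(y(z),\eta(z))$. They satisfy $x\cdot\xi=y(z)\cdot\eta(z)$. By Lemma \ref{phase}(ii), the right-hand side is nonconstant on every irreducible component of $Z^n$. So the possible pairs $((x,\xi),z)$ form a set of dimension at most $2n-1$. Both $y(z)$ and $\eta(z)$ are nonzero, so their common stabilizer has dimension $(n-1)^2$. The triples thus form a set of dimension at most $n^2$. Every nonempty fibre of its projection to $GL_n$ contains a one-dimensional orbit of $\Gm$, so the projection is not dominant.

\begin{proposition}\label{product}
Let $s=b/a$ be as in Lemma \ref{phase}, and let $K_i\in D(\A^{n_i})$ for $i=1,2$. Then $\chi_s(K_1\boxtimes K_2)=\chi_s(K_1)\chi_s(K_2)$.
\end{proposition}

{\it Proof}. Put $n=n_1+n_2$, and let $r$ be the rank of $\cM$. In the notation \eqref{param}, fix general $c$ and $\xi$, and absorb them into $K_1$ and $K_2$ by a translation and a linear twist. The function
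\[ \epsilon(g)=\chi\bigl(\A^n,(K_1\boxtimes K_2)\otimes g^*\cM^{\boxtimes n}\bigr) \]
then has general value $r^n\chi_s(K_1\boxtimes K_2)$ on $GL_n$, and general value $r^n\chi_s(K_1)\chi_s(K_2)$ on the subgroup $G=GL_{n_1}\times GL_{n_2}$. We must show that these agree. Euler characteristics are unchanged on passing to the reduction of an integral model, so we may work with coefficients in a finite field $\Lambda$.

On $\A^{n_i}\times\A^1$, with coordinates $(x,t)$, define
\[ \tilde K_i={\rm pr}_!\bigl(K_i(\zeta^ax)\otimes\cL_{-\zeta^bt}\bigr). \]
Here $K_i(\zeta^ax)$ is the pullback of $K_i$ by $(x,t,\zeta)\mapsto\zeta^ax$, and ${\rm pr}$ forgets the variable $\zeta\in\A^1$. The substitution $\zeta\mapsto\lambda\zeta$ shows that $\tilde K_i$ is homogeneous when $x$ has weight $a$ and $t$ has weight $b$. Consequently every $(x,t;\xi,\tau)\in SS(\tilde K_i)$ satisfies
\begin{equation}\label{euler}
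a\,x\cdot\xi+b\,t\tau=0.
\end{equation}
As $p\nmid b$, the set $SS(\tilde K_i)\cap\{\tau=1\}$ projects isomorphically onto a closed subset $C_i$ of the $(x,\xi)$-space. Since $SS(\tilde K_i)$ is conical, $\Gm$-stable, and of dimension at most $n_i+1$, the set $C_i$ satisfies the hypotheses of Lemma \ref{moving}.

Let $X=(\A^{n_1}\times\A^1)\times(\A^{n_2}\times\A^1)\times W^n$, write $x=(x^{(1)},x^{(2)})$, and put
\[ F=\tilde K_1\boxtimes\tilde K_2\boxtimes\Lambda,\qquad
h_g=t_1+t_2+\sum_{j=1}^n\varphi((gx)_j,w^{(j)}). \]
By \eqref{ss}, $SS(F)$ is contained in the product $S$ of $SS(\tilde K_1)$, $SS(\tilde K_2)$, and the zero section of $T^*W^n$. Let $U$ be the set of $g\in GL_n$ such that $dh_g(v)\notin S$ for all $v\neq0$. The condition $dh_g(v)\in S$ is closed and invariant under $\Gm$, and weighted projective space is proper, so $U$ is open.

We claim that $U$ contains a general $g=(g_1,g_2)\in G$. Suppose $dh_g(v)\in S$. Then $z=((gx)_j,w^{(j)})_j$ lies in $Z^n$. The derivative of $h_g$ with respect to $x$ is ${}^tg\,\eta(z)$, so the two blocks $z^{(i)}$ of $z$ satisfy $(y(z^{(i)}),\eta(z^{(i)}))\in g_iC_i$. By Lemma \ref{moving} we have $z=0$. Hence $x=0$ and $w=0$, and \eqref{euler} gives $t_1=t_2=0$. This proves the claim.

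Finally we compute $\chi(X,F\otimes\cL_{h_g})$. Integration over $t_i$ imposes the condition $\zeta_i^b=1$, and integration over $W^n$ produces $g^*\cM^{\boxtimes n}$, in each case with an even shift. Therefore
\[ \chi(X,F\otimes\cL_{h_g})=\sum_{\zeta_1^b=\zeta_2^b=1}\epsilon\bigl(g\cdot(\zeta_1^{-a},\zeta_2^{-a})\bigr), \]
where the pair of scalars is regarded as an element of $G$. For general $g\in GL_n$ the right-hand side is $b^2r^n\chi_s(K_1\boxtimes K_2)$. For general $g\in G$ it is $b^2r^n\chi_s(K_1)\chi_s(K_2)$. By Proposition \ref{constant} the left-hand side is constant on $U$, and the proof is complete.

\medskip
{\it Proof of Theorem \ref{main}{\rm(c)}}. Suppose first that $K$ and $K'$ are perverse. Then so is $K\boxtimes K'$, and we must show that $\chi_2$ is multiplicative. For odd $p$ this is Proposition \ref{product}. For $p=2$, apply that proposition with $s=2-1/a$, let $a\to\infty$, and use \eqref{cont}. The general case follows from \eqref{exact} and the formula $\pH^m(K\boxtimes K')=\bigoplus_{i+j=m}\pH^iK\boxtimes\pH^jK'$ of \cite[4.2.8]{BBD}.

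\section{Proof of Theorem \ref{main} and the corollaries}

{\it Proof of Theorem \ref{main}}. Part (b) is Lemma \ref{fourier}, and (c) has just been proved. An affine-linear map is a composite of affine automorphisms, which preserve $\mu$, projections $\pi:\A^n\to\A^{n-1}$, and inclusions $i:\A^{n-1}\to\A^n$ of a coordinate hyperplane. The functors $\pi^*$ and $i_!$ are external products with the constant sheaf and with a skyscraper sheaf on $\A^1$. Both of these have multiplicity $1$, so $\pi^*$ and $i_!$ preserve $\mu$ by (c). Since $\nu_2=\mu$, Proposition \ref{projection} shows that $\pi_!$ does not increase $\mu$. By Fourier transform, neither does $i^*$. Duality gives the same conclusion for $u_*$ and $u^!$. On $\A^0$ the multiplicity is the total dimension, so (d) is proved.

In particular $\mu(K)$ bounds the total dimension of every stalk of $K$, so it is positive when $K\neq0$. The rest of (a) follows from \eqref{exact}. Applying (d) to the diagonal and using (c) gives
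\[ \mu(K\otimes K')\leq\mu(K\boxtimes K')=\mu(K)\mu(K'), \]
which is (e). By \eqref{cont} and Lemma \ref{poly}, $\mu(\cL_f)\leq(s-1)^n$ for values of $s$ arbitrarily close to $\delta$. This proves (f).

\medskip
{\it Proof of Corollary \ref{maps}}. Let $E_\Gamma$ be the constant sheaf on the graph $\Gamma\subseteq\A^{n+m}$ of $F$. Each of $F^*$ and $F_!$ is a linear pullback, followed by tensor product with $E_\Gamma$, followed by a linear direct image. By (b), (d), and (e), it suffices to bound $\mu(E_\Gamma)$. Up to a shift, $E_\Gamma$ is obtained from $\cL_{w\cdot y}\otimes\cL_{-w\cdot F(x)}$ by integrating over $w\in\A^m$. By (f) and (d), the two factors have multiplicity at most $1$ and $\delta^{n+m}$.

In particular, the constant sheaf on the surface $y=x_1x_2$ has multiplicity at most $8$. For the second assertion we argue as in Strassen's degree bound \cite{ST} and introduce a new coordinate for the result of each multiplication. The graph of the computation in $\A^{n+t}$ is the intersection of $t$ affine-linear pullbacks of that surface, so its constant sheaf has multiplicity at most $8^t$. An affine-linear map carries it isomorphically onto $\Gamma$.

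\medskip
{\it Proof of Corollary \ref{saving}}. Put $R=q^{i/2}$. If $R\leq\delta-1$ the trivial estimate suffices, so assume $R>\delta-1$. Up to signs, $S_i(f)$ is the sum of the $\alpha^i$, where $\alpha$ runs over the reciprocal zeros and poles of $L(f;t)$. The hypothesis forces $|\alpha|\leq q^{n-\kappa/2}$. If $\alpha$ comes from $H^{n+j}_c$, then also $|\alpha|\leq q^{(n+j)/2}$ by \cite{DE2}. Hence
\[ |\alpha|^i\leq R^{\,n+\min(j,n-\kappa)}\leq(\delta-1)^jR^n\Bigl(\frac{R}{\delta-1}\Bigr)^{n-\kappa}. \]
Sum over $\alpha$ and apply Theorem \ref{sharp}.

\medskip
{\it Proof of Corollary \ref{generic}}. The Fourier transform $K$ of $\cL_f[n]$ is a geometrically simple perverse sheaf, pure of weight $2n$ \cite{KL}, and $\mu(K)\leq(\delta-1)^n$. The conclusion holds wherever $K[-n]$ is a lisse sheaf, possibly zero.

Suppose the support $Y$ of $K$ is not $\A^n$. Restriction to a general affine subspace of complementary dimension shows that $\deg Y\leq\mu(K)$, and $Y$ lies in a hypersurface of degree at most $\deg Y$.

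Otherwise $K$ is the intermediate extension of a lisse sheaf on a dense open set. By purity of the branch locus, $K[-n]$ is lisse off the union $Y$ of the divisors along which this sheaf ramifies. At a general point of each such divisor, $K[-n]$ is a sheaf whose stalk has smaller dimension than the generic one. The restriction $P$ of $K[1-n]$ to a general line therefore satisfies
\[ \deg Y\leq{\rm loc}(P)\leq\mu(P)\leq\mu(K). \]

\section{Proof of Theorem \ref{complexity}}

For $K\in D(\PP^n)$ let $\deg K$ be the multiplicity of the restriction of $K$ to the complement of a general hyperplane. By Theorem \ref{main}(e),
\[ \deg(K\otimes K')\leq\deg K\cdot\deg K'. \]
Theorem \ref{complexity} is thus a consequence of the following comparison.

\begin{proposition}\label{compare}
We have $c(K)\leq(n+1)\deg K$ and $\deg K\leq4(n+1)c(K)$.
\end{proposition}

Choose a general flag $\PP^0\subset\cdots\subset\PP^n$ and write $\A^m=\PP^m\setminus\PP^{m-1}$. Put $e_m(K)=\chi(\A^m,K)$ and $\beta_m(K)=B_c(\A^m,K)$, with $e_{-1}=\beta_{-1}=0$.

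\begin{lemma}\label{polar}
If $K$ is perverse, then $\deg K=\sum_{m=0}^n(-1)^{n-m}(e_m(K)-e_{m-1}(K))$.
\end{lemma}

{\it Proof}. We use the index formula \cite[Theorem 2.2]{SFFK}. Suppose the singular supports of (integral models of) $K,K'\in D(\PP^n)$ meet only in the zero section, and that their fibre product over $\PP^n$ has dimension at most $n$. Then $(-1)^n\chi(\PP^n,K\otimes K')$ is the intersection number of the closures of their characteristic cycles in the projective completion $\overline{T^*\PP^n}$.

The group $GL_{n+1}$ is transitive on $\PP^n$ and on $\PP(T^*\PP^n)$. By a count of dimensions, these hypotheses therefore hold for $K$ and $g^*K'$ when $g$ is general. So for fixed $K'$, the general value of $\chi(\PP^n,K\otimes g^*K')$ is a linear function of the class of $K$ in $CH_n(\overline{T^*\PP^n})$, a group of rank $n+1$. Taking for $K'$ the extension by zero of the constant sheaf on $\A^m$ gives $e_m(K)$. Taking the extension by zero of the twist in \eqref{defmu}, with $l$ general, gives $\deg K$ for any finite collection of perverse $K$.

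Let $P_j$ be the constant perverse sheaf on a linear subspace of dimension $j$, $0\leq j\leq n$. Then $e_m(P_j)$ is $(-1)^j$ for $m\geq n-j$ and is $0$ otherwise. The classes of the $P_j$ are therefore linearly independent, and they form a basis over ${\bf Q}$. For $K=P_j$ both sides of the asserted formula equal $1$, so it holds for every perverse $K$.

\medskip
{\it Proof of Proposition \ref{compare}}. A general $\A^m$ is an affine subspace of the complement of a general hyperplane, so $\beta_m(K)\leq\deg K$ by Theorem \ref{main}(d). By excision,
\[ B_c(\PP^m,K)\leq\beta_0(K)+\cdots+\beta_m(K),\qquad\beta_m(K)\leq2c(K). \]
The first inequality of the proposition follows.

Let $i$ be the inclusion of a general affine hyperplane in $\A^m$, let $j$ be that of its complement, and put
\[ R_m(K)=R\Gamma_c(\A^m,j_*j^*(K|_{\A^m})). \]
For a general hyperplane we have $i^!\simeq i^*[-2]$ on $K|_{\A^m}$. The triangle $i_*i^!\to{\rm id}\to j_*j^*$ then shows that $R_m(K)$ has Euler characteristic $e_m(K)-e_{m-1}(K)$, and that its total dimension $\dim R_m(K)$ is at most $\beta_m(K)+\beta_{m-1}(K)\leq4c(K)$.

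Beilinson's lemma (\cite[Lemma 3.3]{BE1}; see also \cite[section 5.1]{CM}) states that, for $P$ perverse on $\A^m$ and a general hyperplane, $H^\nu_c(\A^m,j_*j^*P)=0$ unless $\nu=0$. So $R_m$ carries each $\pH^\nu K$ to a complex concentrated in degree $m-n$. Hence $\dim R_m(K)=\sum_\nu\dim R_m(\pH^\nu K)$. By Lemma \ref{polar} and Theorem \ref{main}(a),
\[ \deg K=\sum_\nu\sum_{m=0}^n\dim R_m(\pH^\nu K)=\sum_{m=0}^n\dim R_m(K)\leq4(n+1)c(K). \]
This proves the proposition, and with it Theorem \ref{complexity}.

\end{document}
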